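\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\dsum}{\sideset{}{'}\sum}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}

\begin{document}
\title[Lines of vortices without symmetry]{Lines of vortices for the magnetic
Ginzburg--Landau equations in domains without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Ginzburg--Landau equations with applied magnetic field $h$ in a smooth
bounded simply connected planar domain, for $1\ll h\le\e^{-\alpha}$. In every such
domain we construct solutions whose vorticity, divided by $h$, concentrates on smooth
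closed curves as $\e\to0$. More generally, every nondegenerate measure on smooth closed
curves which satisfies the equilibrium condition of Sandier and Serfaty is attained by
solutions.
\end{abstract}
\maketitle

\section{Introduction}

A cylindrical superconductor with cross-section $\Omega$, placed in a magnetic field of
intensity $h$, is described by an order parameter $u:\Omega\to\mathbb C$ and a vector
potential $A:\Omega\to\R^2$. Its equilibria are the critical points of
$$\mathcal G(u,A)=\frac12\int_\Omega|\nabla u-iAu|^2+(\curl A-h)^2
+\frac{(1-|u|^2)^2}{2\e^2},$$
that is, the solutions of
\begin{equation}\label{GL}
\left\{\begin{array}{ll}
-(\nabla-iA)^2u=\e^{-2}u(1-|u|^2)&\text{in }\Omega\\
-\nabla^\perp\curl A=(iu,\nabla u-iAu)&\text{in }\Omega\\
\curl A=h,\quad\nu\cdot(\nabla u-iAu)=0&\text{on }\p\Omega.
\end{array}\right.
\end{equation}
Throughout, $\Omega\subset\R^2$ is smooth, bounded and simply connected,
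$\nabla^\perp=(-\p_2,\p_1)$, and $(\cdot,\cdot)$ is the real scalar product of
$\mathbb C$. Vortices are detected by the vorticity
$\mu(u,A)=\curl(iu,\nabla u-iAu)+\curl A$, which we measure in the norm
$$\|\mu\|_*=\sup\Big\{\int\varphi\,d\mu:\ \varphi=0\text{ on }\p\Omega,\
|\nabla\varphi|\le1\Big\}.$$

Sandier and Serfaty \cite{ss1,ss2} studied solutions with a number of vortices
comparable to $h$. Under an energy bound, they showed that $\mu(u,A)/h$ and $\curl A/h$
subconverge to limits $\mu$ and $H$ with
\begin{equation}\label{london}
-\Delta H+H=\mu\ \text{ in }\Omega,\qquad H=1\ \text{ on }\p\Omega,
\end{equation}
and that, in a weak sense,
\begin{equation}\label{stress}
\dive\big(2\nabla H\otimes\nabla H-(|\nabla H|^2+H^2)\,\mathrm{Id}\big)=0 .
\end{equation}
The description of these limits is Open Problem 14 of \cite{ss2}. Rodiac \cite{r}
proved that if $H\in H^1$, then $\mu$ is the sum of an absolutely continuous measure
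and a measure carried by curves; the case of one smooth curve had been studied by Le
\cite{le}.

It is then natural to ask which of these measures come from solutions of \eqref{GL}.
Absolutely continuous ones arise from global and local minimizers \cite{ss2,cs,cj}.
Measures on lines and circles were obtained by Aydi \cite{ay}, in the disc and in a
periodic model. To our knowledge these symmetric examples were the only ones available
for \eqref{GL}. Concentration on curves in other models is studied in \cite{abm,gh}.

Here we show that lines of vortices occur in every domain. Let $U$ be the Meissner
field,
$$-\Delta U+U=0\ \text{ in }\Omega,\qquad U=1\ \text{ on }\p\Omega.$$
By Hopf's lemma $\p_\nu U>0$. We always assume that
\begin{equation}\label{range}
h=h(\e)\to+\infty\quad\text{and}\quad h\le\e^{-\alpha},
\end{equation}
where $\alpha>0$ is a small absolute constant. This includes the fields of order
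$|\log\e|$.

\begin{theorem}\label{main}
Let $k\ge1$. If $k$ is odd, assume that
\begin{equation}\label{odd}
\int_{\p\Omega}\Big(2\,\p_\nu U-\frac1{\p_\nu U}\Big)\ne0 .
\end{equation}
Then every neighbourhood of $\p\Omega$ contains $k$ nested smooth Jordan curves
$\Gamma_1,\dots,\Gamma_k\subset\Omega$, numbered from the inside, which carry a solution
$$\mu=2\sum_{l=1}^k(-1)^{l-1}|\nabla H|\,\mathcal H^1|_{\Gamma_l},\qquad
|\nabla H|>0\ \text{ on }\Gamma_l,$$
of \eqref{london}--\eqref{stress} with the following property. If $h$ satisfies
\eqref{range}, then for all small $\e$ problem \eqref{GL} has a solution $(u_\e,A_\e)$
such that
\begin{equation}\label{conv}
\big\|h^{-1}\mu(u_\e,A_\e)-\mu\big\|_*\le C/h,\qquad
h^{-1}\curl A_\e\to H\ \text{ in }L^2(\Omega).
\end{equation}
\end{theorem}

For even $k$ there is no condition on $\Omega$. For a domain of given shape,
\eqref{odd} fails for at most finitely many sizes. Indeed, the integral for $t\Omega$
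is analytic in $t$, and $\p_\nu U$ tends uniformly to $0$ as $t\to0$ and to $1$ as
$t\to\infty$.

Theorem \ref{main} follows from a converse of the theorem of Sandier and Serfaty. Let
$\T$ be the disjoint union of $k$ copies $\T_l$ of $\R/2\pi\mathbb Z$. Let
$\gamma:\T\to\Omega$ be a smooth embedding, and let $w=d_lm_l$ on $\T_l$, with constants
$d_l=\pm1$ and $m_l>0$. We call the push-forward $\mu=\gamma_\#(w\,dt)$ a \emph{sheet}.
Every measure with smooth nonvanishing density on $k$ disjoint smooth Jordan curves has
this form. If $G$ is the Dirichlet Green function of $-\Delta+1$, the solution of
\eqref{london} is $H=U+G\mu$. The mean of its two one-sided gradients at $\gamma(t)$ is
\begin{equation}\label{force}
\mathcal F(\gamma)(t)=\nabla U(\gamma(t))
+\mathrm{p.v.}\!\int_\T\nabla_xG(\gamma(t),\gamma(s))\,w(s)\,ds .
\end{equation}
The sheet is \emph{stationary} if $\mathcal F(\gamma)=0$. This says that $H$ is
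constant on each curve and has opposite normal derivatives on the two sides, and it is
equivalent to \eqref{stress}. Shifting the parameter on one circle does not change
$\mu$, so the kernel of $L=D\mathcal F(\gamma)$ then contains the $k$ fields
$\gamma'1_{\T_l}$. We say that a stationary sheet is \emph{nondegenerate} if these
fields span all the smooth solutions of $L\zeta=0$.

\begin{theorem}\label{general}
Let $\mu$ be a nondegenerate stationary sheet, let $h$ satisfy \eqref{range} and put
$n_l=\lfloor m_lh\rfloor$. For all small $\e$ there are a solution $(u_\e,A_\e)$ of
\eqref{GL}, points $a_{l,j}\in\Omega$ and $\sigma_l\in\T_l$ such that
$$\Big\|\mu(u_\e,A_\e)-2\pi\sum_{l=1}^k\sum_{j=1}^{n_l}d_l\delta_{a_{l,j}}\Big\|_*
\le\e^{1/2},\qquad
\Big|a_{l,j}-\gamma\Big(\sigma_l+\frac{2\pi j}{n_l}\Big)\Big|\le\frac Ch .$$
Moreover, \eqref{conv} holds.
\end{theorem}

We do not treat degenerate sheets, nor curves with endpoints or junctions.

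We first place vortices along the curves and correct their positions by a contraction
argument. Two difficulties remain. The vortices can slide along each curve at almost no
cost, so we obtain a torus of approximate equilibria. Moreover these are saddles of the
renormalized energy, and the number of vortices diverges. We pass to \eqref{GL} by a
localized linking argument, which needs no inverse of the linearized Ginzburg--Landau
operator.

The analytic input is the pair of refined Jacobian estimates of Jerrard and Spirn
\cite{js}. Contreras and Jerrard \cite{cj} used them to construct local minimizers with
many vortices, and we follow their way of keeping the vorticity localized. For a bounded
number of vortices, unstable solutions of related problems were constructed in
\cite{ll,pr,dkm}. An interface problem with opposite normal derivatives also governs
concentration on curves for the Liouville equation \cite{kpv}.

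Section \ref{s2} produces nondegenerate sheets. Sections \ref{s3} and \ref{s4} deal with
point vortices. Section \ref{s5} compares their energy with $\mathcal G$, and Section
\ref{s6} completes the proofs.

\section{The limit problem near the boundary}\label{s2}

We look for $H$ as a folded copy of a $C^1$ function; compare the local analysis in
\cite{r}. Fix $k$, let $b>0$ be small, and put $z_l=1+(l-1)b$ for $1\le l\le k+1$. Let
$\psi$ be the continuous function on $(-\infty,z_{k+1}]$ with $\psi(z)=z$ for $z\le1$
and $\psi'=(-1)^l$ on $(z_l,z_{l+1})$. Set $g=\psi\psi'$.

\begin{lemma}\label{exist}
For small $b$ the problem
$$\Delta z=g(z)\ \text{ in }\Omega,\qquad z=z_{k+1}\ \text{ on }\p\Omega$$
has a solution, and $z\to U$ in $C^{1,1/2}(\overline\Omega)$ as $b\to0$. The sets
$\Gamma_l=\{z=z_l\}$, $1\le l\le k$, are nested smooth Jordan curves which converge to
$\p\Omega$ in $C^1$. The function $H=\psi(z)/\psi(z_{k+1})$ solves \eqref{london} for a
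stationary sheet $\mu$ of the form stated in Theorem \ref{main}.
\end{lemma}

\begin{proof}
Choose a collar of $\p\Omega$ and $c>0$ such that $U$ increases at rate at least $2c$
along the outward normals in the collar, and $U\le1-2c$ outside it. Let $\mathcal B$ be
the set of $z\in C^1(\overline\Omega)$ with boundary value $z_{k+1}$ and
$\|z-U\|_{C^1}\le c$. If $z\in\mathcal B$, then $z\le z_{k+1}$, the set $\{z\ge1\}$
lies within distance $kb/c$ of $\p\Omega$, and each $\{z=z_l\}$ is a normal graph over
$\p\Omega$. The function $z-g(z)$ is bounded and vanishes on $\{z<1\}$. Hence
$$\mathcal A(z)=z_{k+1}U+G[z-g(z)]\quad\text{satisfies}\quad
\|\mathcal A(z)-U\|_{W^{2,4}}\le Cb^{1/4}.$$
The map $\mathcal A$ is continuous on $\mathcal B$ because the sets $\{z=z_l\}$ have
measure zero. Schauder's theorem gives a fixed point, and the convergence statements
follow.

On each side of $\Gamma_l$, $g(z)-z$ is constant. Suppose that $\Gamma_l$ is
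$C^{j,1/2}$ and that $z$ is $C^{j,1/2}$ up to $\Gamma_l$ from both sides. Schauder
estimates for transmission problems, applied to $\Delta\p_iz=\p_i[g(z)]$, give the same
regularity for $\nabla z$. Since $\nabla z\ne0$ on $\Gamma_l$, this curve is
$C^{j+1,1/2}$. By induction it is smooth.

Finally $\Delta H=H$ off the curves, and $\nabla H$ changes sign across $\Gamma_l$.
\end{proof}

\begin{lemma}\label{nondeg}
If $k$ is even or \eqref{odd} holds, this sheet is nondegenerate for small $b$.
\end{lemma}

\begin{proof}
\emph{Step 1. The linearized interface conditions.}
Let $\Omega_0,\dots,\Omega_k$ be the components of $\Omega\setminus\bigcup\Gamma_l$,
from the inside. On $\Gamma_l$, let $\nu$ be the outward normal, and let $-$ and $+$
denote inner and outer traces. Put $c_l=H|_{\Gamma_l}$ and $q=|\nabla H|$.

Suppose that $L\zeta=0$, and set $f=\zeta\cdot\nu$. Let $H^\tau$ be the field of the
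sheet given by $\gamma+\tau\zeta$ and the same $w$. It is smooth in $(x,\tau)$ up to the
moving curves from each side, and on these curves
\begin{equation}\label{tau}
\nabla H^{\tau,+}+\nabla H^{\tau,-}=O(\tau^2).
\end{equation}
Put $\varphi=(-1)^l\p_\tau H^\tau|_{\tau=0}$ in $\Omega_l$. Then $\Delta\varphi=\varphi$
in each $\Omega_l$, and $\varphi=0$ on $\p\Omega$. The tangential part of \eqref{tau}
shows that $H^\tau$ is constant on each moving curve up to $O(\tau^2)$. So there are
constants $e_l$ with
$$\varphi^-+qf=e_l,\qquad\varphi^++qf=-e_l\qquad\text{on }\Gamma_l .$$
If $\kappa$ is the curvature of $\Gamma_l$, then $H^\pm_{\nu\nu}=c_l-\kappa H^\pm_\nu$,
and so $H^+_{\nu\nu}+H^-_{\nu\nu}=2c_l$. The normal part of \eqref{tau} therefore gives
$$\p_\nu\varphi^+-\p_\nu\varphi^-=2(-1)^{l-1}c_lf\qquad\text{on }\Gamma_l.$$

The mass of each curve does not depend on $\tau$. By \eqref{tau}, both one-sided fluxes
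of $\nabla H^\tau$ through it are then constant up to $O(\tau^2)$. By the divergence
theorem, so is the integral of $H^\tau$ over each of the $k$ inner regions. Thus
\begin{equation}\label{mass}
(-1)^l\int_{\Omega_l}\varphi+c_{l+1}\int_{\Gamma_{l+1}}f-c_l\int_{\Gamma_l}f=0,
\qquad0\le l\le k-1,
\end{equation}
where the last term is absent for $l=0$.

\emph{Step 2. The limit $b\to0$.}
Put $s_0=0$, $s_l=e_1+\dots+e_l$, $M=\max|s_l|$, and $v=\varphi+2s_l$ in $\Omega_l$.
Then $v$ is continuous, $qf=s_l+s_{l-1}-v$ on $\Gamma_l$, and
$$v=2s_kU+2\sum_{l=1}^kG\big[s_l1_{\Omega_l}
+(-1)^lc_lf\,\mathcal H^1|_{\Gamma_l}\big].$$
We have $0\le G(x,y)\le C(1+|\log|x-y||)$, and $G(x,y)\to0$ as $y\to\p\Omega$, uniformly
for $|x-y|$ bounded below. Hence, for $l\ge1$, the potentials of $1_{\Omega_l}$ and
$\mathcal H^1|_{\Gamma_l}$ tend uniformly to zero as $b\to0$. Also $c_l\to1$ and
$q\to\p_\nu U$. It follows that
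$$\|v-2s_kU\|_\infty=o(1)M,\qquad qf=s_l+s_{l-1}-2s_k+o(1)M\ \text{ on }\Gamma_l .$$
Let $Q=\int_\Omega U=\int_{\p\Omega}\p_\nu U$ and $R=\int_{\p\Omega}1/\p_\nu U$. Then
\eqref{mass} becomes
$$2s_kQ+(s_1-2s_k)R=o(1)M,\qquad s_{l+1}-s_{l-1}=o(1)M\quad(1\le l\le k-1).$$
Up to $o(1)M$, the $s_l$ of even index vanish and those of odd index equal $s_1$. The
first equation now reads $Rs_1=o(1)M$ for even $k$, and $(2Q-R)s_1=o(1)M$ for odd $k$.
In both cases $M=0$ for small $b$, so $\varphi=0$ and $f=0$.

Thus $\zeta=\beta\gamma'$ for a scalar function $\beta$, and
$0=\p_\tau H^\tau|_{\tau=0}=-\int_\T G(\cdot,\gamma(s))\beta'(s)w(s)\,ds$ off the curves.
This forces $\beta'=0$.
\end{proof}

\section{The approximate configuration and its error}\label{s3}

From now on we fix a nondegenerate stationary sheet, and $h$ is large. Let
$Z_l\subset\T_l$ be the grid of multiples of $2\pi/n_l$. Put $Z=\bigcup Z_l$,
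$n=\sum n_l$, and $d_t=d_l$ for $t\in Z_l$. To a configuration $a=(a_t)_{t\in Z}$ of
distinct points of $\Omega$ we associate the measure $\mu_a=2\pi\sum_td_t\delta_{a_t}$
and the renormalized energy
\begin{equation}\label{W}
W(a)=2\pi^2\sum_{s\ne t}d_sd_tG(a_s,a_t)+\pi\sum_tS(a_t)+2\pi h\sum_td_t(U(a_t)-1),
\end{equation}
where $S(x)=\lim_{y\to x}(2\pi G(x,y)+\log|x-y|)$.

We write $\sum'$ for a sum in which each point of $Z_l$ has weight $2\pi/n_l$. Set
$w_h=d_ln_l/h$ on $Z_l$, so that $w_h=w+O(1/h)$. Then
$\nabla_{a_t}W=2\pi hd_tF(a)_t$, where
$$F(a)_t=\nabla U(a_t)+\dsum_{s\ne t}w_h(s)\nabla_xG(a_t,a_s)
+\frac{d_t}{2h}\nabla S(a_t).$$
For $\sigma\in(\R/2\pi\mathbb Z)^k$ let $\gamma_\sigma(t)=\gamma(t+\sigma_l)$ on $\T_l$.
Our approximate configurations are the restrictions of $\gamma_\sigma$ to $Z$. All the
estimates below are uniform in $\sigma$.

The function $G(x,y)-K(x-y)$ is smooth on $\Omega\times\Omega$, where $K$ is the Bessel
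kernel
$$K(x)=-\frac1{2\pi}\log|x|+\kappa_1(x)|x|^2\log|x|+\kappa_2(x),\qquad
\kappa_1,\kappa_2\in C^\infty .$$
For $s,t$ in the same circle and $\tau=t-s$, Taylor's formula gives
\begin{align}
\nabla K(\gamma_\sigma(t)-\gamma_\sigma(s))&=b_0(t)\cot(\tau/2)+k_0(t,s),\label{K1}\\
D^2K(\gamma_\sigma(t)-\gamma_\sigma(s))&=\frac{b_1(t)}{4\sin^2(\tau/2)}
+b_2(t)\cot(\tau/2)+k_1(t,s).\label{K2}
\end{align}
The coefficients $b_j$ are smooth. The matrix $b_1$ is invertible, since in complex
notation $b_1\zeta=\overline{\zeta/(2\pi(\gamma_\sigma')^2)}$. The kernels $k_j$ are of
\emph{logarithmic type}: each is a smooth function plus a smooth multiple of
$\log|\sin(\tau/2)|$. In $k_0$ the coefficient of the logarithm vanishes on the
diagonal.

\begin{lemma}\label{error}
We have $\max_t|F(\gamma_\sigma)_t|\le C/h$.
\end{lemma}

\begin{proof}
We compare $F(\gamma_\sigma)_t$ with $\mathcal F(\gamma_\sigma)(t)=0$. By oddness, the
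cotangent in \eqref{K1} contributes nothing to the sum and nothing to the principal
value in \eqref{force}. The rest of the integrand is bounded and has bounded variation
in $s$, uniformly in $t$. Its Riemann sum therefore differs from its integral by
$O(1/h)$. The missing term $s=t$, the difference $w_h-w$ and the term with $S$ also
contribute $O(1/h)$.
\end{proof}

\section{A contraction argument for the vortices}\label{s4}

For $\zeta:Z\to\R^2$ let $\zeta'$ be the forward difference quotient, and put
$$\|\zeta\|_0^2=\dsum_t|\zeta_t|^2,\qquad\|\zeta\|_1=\|\zeta\|_0+\|\zeta'\|_0 .$$
Then $\|\zeta\|_\infty\le C\|\zeta\|_1$ and $\|\zeta'\|_\infty\le Ch^{1/2}\|\zeta\|_1$.
We keep $|\cdot|$ for the Euclidean norm of $\R^{2n}$. Let $\Pi_\sigma$ be the
orthogonal projection onto
$$E_\sigma=\Big\{\zeta:\ \sum_{t\in Z_l}\zeta_t\cdot\gamma'_\sigma(t)=0
\text{ for all }l\Big\},$$
where $\gamma'_\sigma$ is the derivative of the smooth curve. This projection is the
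same for $|\cdot|$ and for $\|\cdot\|_0$.

\begin{lemma}\label{linear}
For large $h$ and all $\zeta\in E_\sigma$ we have
$\|\zeta\|_1\le C\|\Pi_\sigma DF(\gamma_\sigma)\zeta\|_0$.
\end{lemma}

\begin{proof}
By \eqref{K2},
\begin{equation}\label{split}
DF(\gamma_\sigma)\zeta=w_h\,(b_1\mathcal D_h\zeta-b_2\mathcal C_h\zeta)
+\mathcal R_h\zeta .
\end{equation}
Here $\mathcal D_h$ and $\mathcal C_h$ act on each $Z_l$ separately, by
$$(\mathcal D_h\zeta)_t=\dsum_{s\ne t}\frac{\zeta_t-\zeta_s}{4\sin^2\frac{t-s}2},\qquad
(\mathcal C_h\zeta)_t=\dsum_{s\ne t}\zeta_s\cot\frac{t-s}2,$$
and there are kernels $k_2,k_3$ of logarithmic type such that
$$(\mathcal R_h\zeta)_t=\big(D^2U(\gamma_\sigma(t))+O(1/h)\big)\zeta_t
+\dsum_{s\ne t}w_h(s)\big(k_2(t,s)\zeta_t+k_3(t,s)\zeta_s\big).$$
On the mode $e^{ipt}$, $|p|\le n_l/2$, the operators $\mathcal D_h$ and $\mathcal C_h$
have the eigenvalues
$$\pi|p|\Big(1-\frac{|p|}{n_l}\Big)\qquad\text{and}\qquad
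-2\pi i\,\mathrm{sgn}(p)\Big(1-\frac{2|p|}{n_l}\Big).$$
These are classical trigonometric sums, familiar from the theory of vortex polygons
\cite{hav}. By Schur's test $\mathcal R_h$ is uniformly bounded for $\|\cdot\|_0$.
Consequently
\begin{equation}\label{garding}
C^{-1}\|\zeta\|_1\le\|DF(\gamma_\sigma)\zeta\|_0+\|\zeta\|_0\le C\|\zeta\|_1 .
\end{equation}

The operator $L_\sigma=D\mathcal F(\gamma_\sigma)$ has the form \eqref{split} with
integrals in place of sums, and with the symbols $\pi|p|$ and $-2\pi i\,\mathrm{sgn}(p)$.
All its terms except the first are bounded on every $H^j(\T)$. Thus every $H^1$ solution
of $L_\sigma\zeta=0$ is smooth. Also $L_\sigma$ is symmetric with respect to $w\,dt$,
because $G$ is symmetric.

Suppose that the lemma fails. Then along a sequence $h\to\infty$, $\sigma\to\sigma_*$,
there are $\zeta^h\in E_\sigma$ and numbers $c^h_l$ with
$$\|\zeta^h\|_1=1,\qquad
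\Big\|DF(\gamma_\sigma)\zeta^h-\sum_lc^h_l\gamma'_\sigma1_{Z_l}\Big\|_0\to0 .$$
By \eqref{garding} we may assume that $c_l^h\to c_l$. We may also assume that the
piecewise linear interpolants of $\zeta^h$ converge uniformly to some
$\zeta\in H^1(\T)$. Test with a smooth function and move $\mathcal D_h$ and
$\mathcal C_h$ onto it. The formulas for the eigenvalues and the integrability of the
logarithm give, in the limit,
$$L_{\sigma_*}\zeta=\sum_lc_l\gamma'_{\sigma_*}1_{\T_l}.$$
Pairing with the kernel element $\gamma'_{\sigma_*}1_{\T_l}$ shows that $c_l=0$. Since
$\zeta$ is orthogonal to these fields, nondegeneracy gives $\zeta=0$. Now
\eqref{garding} yields $\|\zeta^h\|_1\to0$, a contradiction.
\end{proof}

\begin{lemma}\label{reduction}
For large $h$ there are configurations $a^\sigma=\gamma_\sigma+\zeta^\sigma$, smooth in
$\sigma$, with
$$\zeta^\sigma\in E_\sigma,\qquad\|\zeta^\sigma\|_1\le C/h,\qquad
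\Pi_\sigma\nabla W(a^\sigma)=0 .$$
The points of $a^\sigma$ are at mutual distance at least $1/(Ch)$. All the eigenvalues
of the restriction of $D^2W(a^\sigma)$ to $E_\sigma$ have modulus at least $1$.
\end{lemma}

\begin{proof}
Let $\|\zeta\|_1\le h^{-3/4}$, so that $\|\zeta\|_\infty+\|\zeta'\|_\infty\le Ch^{-1/4}$.
Since $|D^3K(x)|\le C|x|^{-3}$, replacing $\gamma_\sigma$ by $\gamma_\sigma+\zeta$
changes the left side of \eqref{K2} by at most $Ch^{-1/4}\tau^{-2}$, where $|\tau|\le\pi$.
For any $\omega$ we have
$\|\omega-\omega(\cdot-\tau)\|_0\le|\tau|\,\|\omega'\|_0$ on each $Z_l$, and
$\sum'_{\tau\ne0}|\tau|^{-1}\le C\log h$. All the other terms of $DF$ have smooth
coefficients. Therefore
\begin{equation}\label{lip}
\big\|\big(DF(\gamma_\sigma+\zeta)-DF(\gamma_\sigma)\big)\omega\big\|_0
\le Ch^{-1/4}\log h\,\|\omega\|_1 .
\end{equation}
By Lemma \ref{linear} and \eqref{lip}, the map
$$\zeta\mapsto\zeta-\big(\Pi_\sigma DF(\gamma_\sigma)|_{E_\sigma}\big)^{-1}
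\Pi_\sigma F(\gamma_\sigma+\zeta)$$
has Lipschitz constant at most $1/2$ on the ball $\|\zeta\|_1\le h^{-3/4}$ of $E_\sigma$.
By Lemma \ref{error} it moves the origin by at most $C/h$. Let $\zeta^\sigma$ be its
fixed point. The separation of the points follows from
$\|(\zeta^\sigma)'\|_\infty\le Ch^{-1/2}$.

By \eqref{lip}, the estimate of Lemma \ref{linear} also holds at $a^\sigma$. The
implicit function theorem gives smoothness in $\sigma$. Finally
$D^2W=2\pi h\,\mathrm{diag}(d_t)DF$, and $\mathrm{diag}(d_t)$ commutes with $\Pi_\sigma$.
So the eigenvalues have modulus at least $h/C$.
\end{proof}

From here on, $X\lesssim Y$ means that $X\le\e^{-N\alpha}Y$ for small $\e$, with an
absolute constant $N$. Thus constants, $|\log\e|$ and fixed powers of $h$ are all
$\lesssim1$. Only finitely many values of $N$ occur, and $\alpha$ is chosen small with
respect to all of them. We set
$$\rho=\e^{1/20},\qquad\eta=\e^{1/6},\qquad
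c=\min_\sigma W(a^\sigma)=W(a^{\sigma_0}),$$
and we introduce the tube
$$\mathcal T=\{a^\sigma+y:\ y\in E_\sigma,\ |y|<3\rho\}\subset\R^{2n}.$$
Fix $\ell=1/(Ch)$ so that the discs $B(a_t,4\ell)$ are disjoint and contained in
$\Omega$ for all $a\in\mathcal T$. Then $W$ and its derivatives up to order three are
$\lesssim1$ on $\mathcal T$. Differentiating the equations of Lemma \ref{reduction}
gives $|\p_\sigma a^\sigma|\lesssim1$.

For $a\in\mathcal T$, the parameter $\sigma$ is determined up to $O(1/h)$ because
$\gamma$ is an embedding. It is then determined exactly by the equations
$\sum'_{t\in Z_l}(a_t-\gamma_\sigma(t))\cdot\gamma'_\sigma(t)=0$, whose derivatives in
$\sigma_l$ are bounded away from zero. Hence $\mathcal T$ is open, and $\sigma=\sigma(a)$
and $y=y(a)$ are smooth functions on it with $|Dy|\lesssim1$.

Let $E^\pm_\sigma$ be the positive and negative spaces of the Hessian in Lemma
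\ref{reduction}. They depend smoothly on $\sigma$. Put
$$\mathcal P=\{a^\sigma+y\in\mathcal T:\ y\in E^+_\sigma\},\qquad
\mathcal Q=\{a^{\sigma_0}+y:\ y\in E^-_{\sigma_0},\ |y|\le\rho\}.$$

\begin{lemma}\label{geometry}
For small $\e$ the following hold.
\begin{itemize}
\item[(i)] On $\mathcal T$ we have $c-W\lesssim\rho^2$ and $|\nabla W(a)|\ge|y(a)|/2$.
\item[(ii)] $W\ge c$ on $\mathcal P$, $W\le c$ on $\mathcal Q$, and $W\le c-\rho^2/4$ on
$\p\mathcal Q$.
\item[(iii)] Every map $\mathcal Q\to\mathcal T$ which is homotopic to the inclusion,
relative to $\p\mathcal Q$, meets $\mathcal P$.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow from Lemma \ref{reduction} and Taylor's formula in $y$, since
$\rho\sup_{\mathcal T}|D^3W|\to0$. The set $\mathcal P$ is a relatively closed
submanifold of $\mathcal T$, and the disc $\mathcal Q$ meets it transversally, at its
centre only. So (iii) is the homotopy invariance of the intersection number modulo two.
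\end{proof}

\section{The energy estimate}\label{s5}

We use the standard notation
$$e_\e(u)=\frac{|\nabla u|^2}2+\frac{(1-|u|^2)^2}{4\e^2},\quad
\mathcal E(u)=\int_\Omega e_\e(u),\quad j(u)=(iu,\nabla u),\quad
Ju=\tfrac12\curl j(u).$$
Let $G_0$ be the Dirichlet Green function of $-\Delta$. The canonical harmonic map
$u_*:\Omega\setminus\{a_t\}\to S^1$ of a configuration $a$ has current
$j_*=-\nabla^\perp G_0\mu_a$. Its renormalized energy $W_0(a)$ is given by the first two
terms of \eqref{W}, with $G_0$ in place of $G$. With $\varkappa$ the core constant of
\cite{bbh}, the excess energy is
$$\Sigma(u,a)=\mathcal E(u)-n(\pi|\log\e|+\varkappa)-W_0(a).$$
Let $4\rho_a$ be the least distance of a point of $a$ from the others or from $\p\Omega$.

\begin{proposition}[Jerrard--Spirn {\cite[Theorems 2 and 3]{js}}]\label{JS}
Let $\e$ be small, $u\in H^1(\Omega;\mathbb C)$, and let $a$ be a configuration of $n$
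points with degrees $\pm1$. Assume that $n$, $1/\rho_a$ and $\mathcal E(u)$ are at most
$\e^{-1/200}$, and that $\|2Ju-\mu_a\|_*\le\e^{1/2}$. Then
\begin{equation}\label{JS1}
\int_{\Omega\setminus\bigcup B(a_t,\e^{1/5})}e_\e(|u|)
+\frac14\Big|\frac{j(u)}{|u|}-j_*\Big|^2\le\Sigma(u,a)+\e^{1/5}.
\end{equation}
If also $\Sigma(u,a)\le1$, there is a configuration $a'$ with
\begin{equation}\label{JS2}
\max_t|a'_t-a_t|\le Cn^{-4},\qquad\|2Ju-\mu_{a'}\|_*\le\e^{3/4}.
\end{equation}
\end{proposition}

This is a weakened form of the results of \cite{js}. There the error in \eqref{JS1} is
$C\big(n^5\rho_a^{-1}(\e^{1/2}+\e\mathcal E(u))\big)^{1/2}$, and for $\Sigma\le1$ the
last bound in \eqref{JS2} is $C\e(n+n^5\rho_a^{-1}+\mathcal E(u))$.

Next we eliminate the vector potential. For $\xi\in H^2\cap H^1_0(\Omega)$ we have
$\mathcal G(u,\nabla^\perp\xi)=\mathcal E(u)+\Phi_u(\xi)$, where
$$\Phi_u(\xi)=\int_\Omega2\xi\,Ju+\tfrac12|u|^2|\nabla\xi|^2+\tfrac12(\Delta\xi-h)^2 .$$
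Define $\Phi_a$ in the same way, with $\mu_a$ in place of $2Ju$ and $1$ in place of
$|u|^2$. These coercive quadratic functionals have unique minimizers $\xi_u$ and $\xi_a$.
The Euler--Lagrange equation gives
$$\Delta\xi_a=hU+G\mu_a,\qquad\xi_a=h(U-1)+(G-G_0)\mu_a .$$
Hence, with a constant $C_h=O(h^2)$ independent of $a$,
$$\min\Phi_a=C_h+h\int(U-1)\,d\mu_a+\frac12\iint(G-G_0)\,d\mu_a\,d\mu_a
=C_h+W(a)-W_0(a).$$
We shall find a critical point of
$$I(u)=\mathcal E(u)+\min\Phi_u-n(\pi|\log\e|+\varkappa)-C_h .$$
This functional is smooth on $H^1(\Omega;\mathbb C)$. If $u$ is critical for $I$, then
$(u,\nabla^\perp\xi_u)$ solves \eqref{GL}, because variations of $A$ by gradients are
accounted for by gauge invariance.

\begin{lemma}\label{energy}
Let $a\in\mathcal T$, $\|2Ju-\mu_a\|_*\le\e^{1/2}$ and $I(u)\le c+2\eta$. Then
\begin{itemize}
\item[(i)] $\mathcal E(u)+\|\xi_u\|_{W^{2,6}}+\|\xi_a\|_{W^{2,6}}\lesssim1$ and
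$\|\xi_u-\xi_a\|_{W^{2,3}}\lesssim\e^{1/8}$;
\item[(ii)] $I(u)\ge W(a)-2\e^{1/5}$;
\item[(iii)] both sides of \eqref{JS1} are $\lesssim\rho^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $A=\nabla^\perp\xi_u$. We have $\mathcal G(u,A)\lesssim1$, so
$\|\xi_u\|_{H^2}\lesssim1$ and $\|1-|u|^2\|_2\lesssim\e$. Then
$\|Au\|_2\le\|A\|_4\|u\|_4\lesssim1$, and therefore $\mathcal E(u)\lesssim1$. The field
$B=\Delta\xi_u$ solves
$$-\Delta B+B=2Ju+\dive\big((1-|u|^2)\nabla\xi_u\big),\qquad B=h\text{ on }\p\Omega .$$
Since $\|Ju\|_1+\|(1-|u|^2)\nabla\xi_u\|_{3/2}\lesssim1$, we get
$\|B\|_6\le C\|B\|_{W^{1,3/2}}\lesssim1$. The same bound holds for $\Delta\xi_a$. This
proves the first part of (i).

In particular $\nabla\xi_u$ and $\nabla\xi_a$ are $\lesssim1$ in $C^{0,1/2}$. So
$|\Phi_u-\Phi_a|\lesssim\e^{1/2}$ at both $\xi_u$ and $\xi_a$. By minimality and
convexity,
$$|\min\Phi_u-\min\Phi_a|+\|\xi_u-\xi_a\|^2_{H^2}\lesssim\e^{1/2}.$$
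Interpolation between $H^2$ and $W^{2,6}$ completes (i). We also obtain
$|I(u)-W(a)-\Sigma(u,a)|\lesssim\e^{1/2}$. Now (ii) follows from \eqref{JS1}, and (iii)
from Lemma \ref{geometry}(i).
\end{proof}

Let $\chi$ be a smooth cut-off with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. We
locate the vortices of $u$ by means of the moments
$$M_t(u,a)=\int_\Omega(x-a_t)\,\chi(|x-a_t|/\ell)\,2Ju\,dx .$$

\begin{lemma}\label{test}
There is a continuous map $a\mapsto u^a$ from $\mathcal Q$ to $H^1$ such that
$$M_t(u^a,a)=0\ \text{ for all }t,\qquad\|2Ju^a-\mu_a\|_*\lesssim\e,\qquad
I(u^a)\le W(a)+\eta .$$
\end{lemma}

\begin{proof}
Normalize $u_*$ to equal $1$ at a fixed boundary point. In polar coordinates
$(r,\theta)$ around $a_t$ we have $u_*=e^{i(d_t\theta+\varphi_t)}$ on $B(a_t,\ell)$, with
$\varphi_t$ harmonic and $|\nabla\varphi_t|\lesssim1$.

Let $f(r)e^{i\theta}$ be the radial vortex for $\e=1$. It is well known (see
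\cite{bbh,pr,ss2}) that $f$ is increasing, $1-f=O(r^{-2})$, $f'=O(r^{-3})$, and that its
energy in $B(0,R)$ is $\pi\log R+\varkappa+O(R^{-2})$. Put $r_0=\e^{1/2}$. In
$B(a_t,2r_0)$ we define
$$u^a=\min\Big\{1,\frac{f(r/\e)}{f(r_0/\e)}\Big\}
\exp i\Big(d_t\theta+\varphi_t+\chi(r/r_0)\big(\varphi_t(a_t)-\varphi_t\big)\Big),$$
and we set $u^a=u_*$ elsewhere.

The Jacobian $Ju^a$ is supported in the discs $B(a_t,r_0)$. In each of them it is radial,
has integral $\pi d_t$, and satisfies $\int r|Ju^a|\le C\e$. This gives the first two
claims. On each circle around $a_t$, the field $\nabla\theta$ is orthogonal in $L^2$ to
the gradient of any single-valued function. Hence
$|\Sigma(u^a,a)|\lesssim r_0^2+(\e/r_0)^2\lesssim\e$. Finally
$|\Phi_{u^a}(\xi_a)-\Phi_a(\xi_a)|\lesssim\e$, and the last claim follows.
\end{proof}

\section{A linking argument and the proof of the main theorems}\label{s6}

We work on the set
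$$\mathcal N=\big\{(u,a)\in H^1\times\mathcal T:\ \|2Ju-\mu_a\|_*<\e^{1/2},\
M_t(u,a)=0\text{ for all }t\big\}.$$
The moment $M_t$ depends on $a$ only through $a_t$, and on $\mathcal N$ we have
$\p_{a_t}M_t=-2\pi d_t\,\mathrm{Id}+O(h\e^{1/2})$. So $\mathcal N$ is a smooth Hilbert
manifold, which is locally the graph of a function $a=a(u)$. We use $u$ as a local
coordinate. For $v\in H^1$,
\begin{equation}\label{da}
|da(v)|\lesssim\max_t|d_uM_t(v)| .
\end{equation}

\begin{lemma}\label{closed}
On $\mathcal S=\{(u,a)\in\mathcal N:\ |y(a)|\le2\rho,\ I(u)\le c+2\eta\}$ we have
$\|2Ju-\mu_a\|_*\lesssim\e^{3/4}$. In particular, $\mathcal S$ is closed in
$H^1\times\R^{2n}$.
\end{lemma}

\begin{proof}
By Lemma \ref{energy}(iii) we have $\Sigma(u,a)\le1$, so there is $a'$ as in \eqref{JS2}.
The test function in $M_t$ has a bounded Lipschitz constant, and it equals $x-a_t$ near
$a'_t$. Thus $M_t(u,a)=0$ gives $|a'_t-a_t|\le C\e^{3/4}$, and the estimate follows.
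\end{proof}

Let $\lambda(a)$ be a smooth nondecreasing function of $|y(a)|$, which is constant for
$|y|\le\rho/2$ and equal to $|y|$ for $|y|\ge\rho$. We choose it with
$|\nabla\lambda|\lesssim1$ and regard it as a function on $\mathcal N$. We first find a
point which is critical up to a small multiple of $d\lambda$, and then show that this
term vanishes.

\begin{proposition}\label{link}
There are $(u,a)\in\mathcal S$ and $\beta\in\R$ such that $dI=\beta\,d\lambda$ at $(u,a)$
and $|\beta|\le8\eta/\rho$.
\end{proposition}

\begin{proof}
\emph{Step 1. Almost critical points.}
For $\delta>0$ give $\mathcal N$ the Riemannian metric
$$\|v\|_\delta^2=\delta^2\|v\|_{H^1}^2+(d\lambda(v))^2 .$$
We claim that the gradient of $I$ in this metric satisfies
$\|\nabla I\|_\delta\le8\eta/\rho$ at some point of $\mathcal S$.

Suppose not. Take a smooth $\vartheta:\R\to[0,1]$ which vanishes below $c-2\eta$ and
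equals $1$ above $c-\eta$. Follow the flow of
$-\vartheta(I)\nabla I/\|\nabla I\|_\delta^2$ from the points $(u^a,a)$,
$a\in\mathcal Q$. Initially $I\le c+\eta$ and $\lambda\le\rho$, and $I$ does not increase.
Up to time $2\eta$, a trajectory in $\mathcal S$ has length at most $\rho/4$. So it stays
in $\{|y|\le5\rho/4\}$ and has finite length in $H^1$. Since $\mathcal S$ is closed, the
flow exists up to time $2\eta$ and remains in $\mathcal S$. At that time $I\le c-\eta$ on
every trajectory.

The points over $\p\mathcal Q$ do not move, because there
$I\le c-\rho^2/4+\eta<c-2\eta$. By Lemma \ref{geometry}(iii), some trajectory ends at a
point $(u,a)$ with $a\in\mathcal P$. Lemmas \ref{geometry}(ii) and \ref{energy}(ii) give
$I(u)\ge c-2\e^{1/5}>c-\eta$. This contradiction proves the claim.

\emph{Step 2. Compactness.}
Keep $\e$ fixed and let $\delta\to0$. Step 1 gives $(u_m,a^m)\in\mathcal S$ and
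$|\beta_m|\le8\eta/\rho$ with $dI-\beta_md\lambda\to0$ in the dual of $H^1$. By Lemma
\ref{energy}(i), $u_m$ is bounded in $H^1$ and $\nabla\xi_{u_m}$ is bounded in
$L^\infty$. For a Lipschitz function $\omega$ vanishing on $\p\Omega$,
\begin{equation}\label{dJ}
d\Big(\int\omega\,Ju\Big)(v)=-\int\nabla^\perp\omega\cdot(iv,\nabla u).
\end{equation}
Therefore
$$(dI-\beta_md\lambda)(v)=\int(\nabla u_m,\nabla v)+\int(f_m,v),$$
with $f_m$ bounded in $L^2$. It follows that a subsequence of $u_m$ converges strongly in
$H^1$. We conclude by Lemma \ref{closed}.
\end{proof}

\begin{proposition}\label{multiplier}
For small $\e$, the point found in Proposition \ref{link} satisfies $|y(a)|<\rho/2$.
Hence $dI(u)=0$.
\end{proposition}

\begin{proof}
We show that $|\nabla W(a)|\lesssim\rho^2$. By Lemma \ref{geometry}(i) this is enough.
Note that $|\beta|\le8\e^{7/60}\le\rho^2$. The equation $dI=\beta\,d\lambda$ gives
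$\Delta u\in L^2$, so $u\in H^2_{\rm loc}$. We write $j=j(u)$.

\emph{Step 1. Variations of the phase.}
Let $\varphi$ be smooth with $|\nabla\varphi|\lesssim1$, and take $v=i\varphi u$. Then
$d\mathcal E(v)=\int\nabla\varphi\cdot j$. For $\omega$ as in \eqref{dJ},
$$\Big|d\Big(\int\omega\,2Ju\Big)(v)\Big|
=\Big|\int(1-|u|^2)\nabla^\perp\omega\cdot\nabla\varphi\Big|
\lesssim\e\|\nabla\omega\|_\infty .$$
We apply this to $\xi_u$ and to the test functions in $M_t$. Using \eqref{da}, we find
$|\int\nabla\varphi\cdot j|\lesssim\e$.

Now let $Y$ be a smooth vector field with $\|Y\|_{C^1}\lesssim1$. As in \cite{js}, we
write $Y=\nabla\varphi+\nabla^\perp\omega$, with $\omega=0$ on $\p\Omega$ and
$|\nabla\varphi|+|\nabla\omega|\lesssim1$. Since $\int\nabla\varphi\cdot j_*=0$ and
$\curl(j-j_*)=2Ju-\mu_a$, we get $|\int Y\cdot(j-j_*)|\lesssim\e^{1/2}$. Also
$\big\|j-j/|u|\big\|_1\le\|\nabla u\|_2\|1-|u|\|_2\lesssim\e$. Hence
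\begin{equation}\label{weak}
\Big|\int Y\cdot\Big(\frac j{|u|}-j_*\Big)\Big|\lesssim\e^{1/2}.
\end{equation}

\emph{Step 2. Translation of one vortex.}
Fix $t\in Z$ and a unit vector $e$. Put $X(x)=e\,\chi(|x-a_t|/\ell)$ and
$v=-X\cdot\nabla u$. Then
$$d\mathcal E(v)=\int e_\e(u)\dive X-\sum_{p,q}\p_pX_q\,(\p_pu,\p_qu),$$
and almost everywhere $(\p_pu,\p_qu)=\p_p|u|\,\p_q|u|+j_pj_q/|u|^2$. The support of $DX$
lies in the region of integration of \eqref{JS1}.

Expand $j/|u|=j_*+(j/|u|-j_*)$. The terms which are linear in the difference are
controlled by \eqref{weak}. The terms which are quadratic in it, and those involving only
$|u|$, are $\lesssim\rho^2$ by Lemma \ref{energy}(iii). What remains is
$$\int\tfrac12|j_*|^2\dive X-DX:j_*\otimes j_*=e\cdot\nabla_{a_t}W_0(a).$$
This classical identity holds because the renormalized energy of $u_*$, transported by
the flow of $X$, is at least $W_0$ of the transported configuration, with equality at
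time zero. Thus
\begin{equation}\label{dE}
|d\mathcal E(v)-e\cdot\nabla_{a_t}W_0(a)|\lesssim\rho^2 .
\end{equation}

For the magnetic part we have
$$d(\min\Phi_u)(v)=\int X\cdot\nabla\xi_u\,2Ju
+\frac12\int(|u|^2-1)\dive\big(|\nabla\xi_u|^2X\big).$$
The last integral is $\lesssim\e$ in modulus. The function $X\cdot\nabla\xi_u$ is
$\lesssim1$ in $C^{0,1/2}$, and $2Ju-\mu_a$ has total variation $\lesssim1$. Mollifying
at scale $\e^{1/2}$, we may replace $2Ju$ by $\mu_a$ with an error $\lesssim\e^{1/4}$. By
Lemma \ref{energy}(i), we may then replace $\xi_u$ by $\xi_a$ with an error
$\lesssim\e^{1/8}$. Since $\xi_a$ minimizes $\Phi_a$,
$$\int X\cdot\nabla\xi_a\,d\mu_a=e\cdot\nabla_{a_t}\min\Phi_a
=e\cdot\nabla_{a_t}(W-W_0)(a).$$
Together with \eqref{dE}, this gives $|dI(v)-e\cdot\nabla_{a_t}W(a)|\lesssim\rho^2$.

On the other hand $|d_uM_s(v)|\le C\|Ju\|_1\lesssim1$ for every $s$. By \eqref{da},
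$|dI(v)|=|\beta\,d\lambda(v)|\lesssim\rho^2$. As $t$ and $e$ are arbitrary,
$|\nabla W(a)|\lesssim\rho^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $(u,a)$ be given by Propositions \ref{link} and \ref{multiplier}, and let
$A=\nabla^\perp\xi_u$. Then $(u,A)$ solves \eqref{GL}. Since
$\mu(u,A)=2Ju+\curl((1-|u|^2)A)$, Lemma \ref{closed} gives
$\|\mu(u,A)-\mu_a\|_*\lesssim\e^{3/4}$. By Lemma \ref{reduction},
$|a_t-\gamma_\sigma(t)|\le C/h$ with $\sigma=\sigma(a)$. These are the two estimates in
the statement.

Comparing Riemann sums with integrals, we get $\|\mu_a/h-\mu\|_*\le C/h$. This proves the
first part of \eqref{conv}. The functions $\Delta\xi_a/h=U+G\mu_a/h$ are bounded in
$W^{1,3/2}$ and converge to $H$ as distributions, hence in $L^2$. Since
$\curl A=\Delta\xi_u$, the second part of \eqref{conv} follows from Lemma
\ref{energy}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
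For small $b$, the sheet of Lemma \ref{exist} lies in the given neighbourhood of
$\p\Omega$, and it is nondegenerate by Lemma \ref{nondeg}. We apply Theorem
\ref{general} to it.
\end{proof}

\end{document}
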